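\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Note}{Note}
\DeclareMathOperator{\sech}{sech}
\def\RR{\mathbb{R}}
\def\cN{\mathcal{N}}
\def\cL{\mathcal{L}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\ve{\varepsilon}
\def\vp{\varphi}

\title{Existence of true internal solitary waves below the critical speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Euler equations for a stratified fluid have exponentially localized solitary waves at a sequence of speeds decreasing to the second long-wave speed. These speeds are subcritical and resonant, and the exact waves previously constructed there have periodic tails. The density may be any positive nonincreasing function, layered or continuous, with nonzero Korteweg--de Vries coefficient. The result gives true internal solitary waves under a free surface and true mode-2 waves under a rigid lid. The proof adapts the quasi-solution method of Costin, Huang and Tanveer and requires no information on Stokes constants.
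\end{abstract}
\maketitle

\section{Introduction and Main result}

A stably stratified fluid of finite depth carries long waves at speeds $c_1>c_2>\cdots$, and formal theory attaches a Korteweg--de Vries (KdV) solitary wave to each of them \cite{PS}. The rigorous theory of solitary waves concerns speeds above the critical speed $c_1$ (see \cite{Turner}, \cite{Kirch}, \cite{AT}, \cite{CWW} and the survey \cite{survey}). Under a free surface, however, $c_1$ belongs to the surface wave, and the ordinary internal wave travels at about $c_2$. Under a rigid lid, $c_2$ is the speed of mode-2 waves.

A long wave with speed near $c_2$ resonates with a short wave of the first mode and is expected to shed an oscillatory tail \cite{AG}. Accordingly, the known existence theorems produce waves which tend to small periodic ones (\cite{SS}; cf.\ also \cite{Lombardi}, \cite{JBL}). To our knowledge it has remained open whether a wave with such a speed can decay at both ends. The evidence in favor comes from computations for particular three-layer fluids (\cite{BCM}, \cite{DBM}) and from the Boussinesq approximation with a mid-depth symmetry, which decouples the two modes. Related theorems are negative. A homogeneous fluid has no subcritical solitary gravity waves \cite{KLW}, and the similar resonance caused by surface tension destroys the KdV wave for Bond numbers just below $1/3$ \cite{Sun}.

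Here we answer the question affirmatively, for every stratification satisfying the usual KdV nondegeneracy condition.

\centerline{*}

Let the fluid at rest occupy $0<y<1$ and have a nonincreasing density $\rho:[0,1]\to(0,\infty)$, continuous at the endpoints. In a frame moving with speed $c$, write the streamline of undisturbed height $s$ as $y=s+u(x,s)$, with $1+u_s>0$. On this streamline the density is $\rho(s)$ and the velocity is $c(1,u_x)/(1+u_s)$. Put
\[
\lambda=\frac{g}{c^2},\qquad f(\xi_1,\xi_2)=\frac{\xi_1^2+\xi_2^2}{2(1+\xi_2)},\qquad f_j=\frac{\partial f}{\partial \xi_j}(u_x,u_s).
\]
Bernoulli's law gives the pressure $\Pi=g\int_s^1\rho+c^2\rho\,(f_2-\lambda u)$. The Euler equations then reduce to the vertical momentum balance $c^2\rho\,\partial_xf_1+\Pi_s+g\rho(1+u_s)=0$. At $s=0$ we have $u=0$. At $s=1$ we have $\Pi=0$ (free surface) or $u=0$ (lid).

For a free surface let $V=\{\chi\in H^1(0,1):\chi(0)=0\}$ and $m=-d\rho+\rho(1)\delta_1$. For a lid let $V=H_0^1(0,1)$ and $m=-d\rho$. In both cases $\int\vp\chi\,dm=\int_0^1\rho\,(\vp\chi)'ds$ on $V$, and the problem takes the standard form (cf.\ \cite{Turner}, \cite{AT})
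\begin{equation}\label{eq:main}
\cN(u)(\chi):=-\partial_x\int_0^1\rho f_1\chi\,ds+\int_0^1\rho f_2\chi'\,ds-\lambda\int u\chi\,dm=0,\qquad \chi\in V,
\end{equation}
with $u(x,\cdot)\in V$. This includes the continuity of the pressure across interfaces. A \emph{solitary wave} is a nonzero solution for which $u$ and $\nabla u=(u_x,u_s)$ tend to zero uniformly as $x\to\pm\infty$.

{\em Modes}. Define
\[
\langle\vp,\chi\rangle=\int_0^1\rho\vp\chi\,ds,\qquad B(\vp,\chi)=\int_0^1\rho\vp'\chi'\,ds-\lambda\int\vp\chi\,dm .
\]
The long-wave speeds are $c_j=\sqrt{g/\lambda_j}$, where $\lambda_1<\lambda_2<\cdots$ are the values of $\lambda$ at which $B$ has a kernel in $V$. The speed $c_2$ exists unless $m$ is a multiple of one point mass. Under a free surface this only asks that $\rho$ be nonconstant. The nondegeneracy condition is
\begin{equation}\label{eq:nondeg}
\int_0^1\rho\,(\vp')^3\,ds\ne0,\qquad\text{where $\vp$ spans the kernel of $B$ at $\lambda=\lambda_2$.}
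\end{equation}
For $c$ slightly above $c_2$, the two lowest eigenvalues of $B$ relative to $\langle\cdot,\cdot\rangle$ are $-k^2$ and $\kappa^2$. Here $k>0$ stays away from zero and $\kappa^2\asymp c-c_2$ (Lemma \ref{modes}). We use $\kappa>0$ as the parameter in place of $c$. Let $\vp_1,\vp_2$ be the normalized eigenfunctions. By \eqref{eq:nondeg} we can choose the sign of $\vp_2$ so that $J:=\int_0^1\rho(\vp_2')^3ds$ has a positive limit as $\kappa\to0$. The KdV profile is
\begin{equation}\label{eq:p0}
p_0(x)=\frac{\kappa^2}{J}\sech^2\frac{\kappa x}{2},\qquad -p_0''+\kappa^2p_0=\tfrac32Jp_0^2 .
\end{equation}

\begin{Theorem}\label{Thm1}
Assume that $c_2$ exists and that \eqref{eq:nondeg} holds. Then \eqref{eq:main} has even, exponentially decaying solitary waves for a sequence of speeds $c\downarrow c_2$. More precisely, at least one of the following holds, with errors uniform in $(x,s)$.
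\begin{itemize}
\item[(a)] For every small $\kappa>0$ there is such a wave with $u=p_0(x)\vp_2(s)+O(\kappa^3)$.
\item[(b)] Let $\kappa_1>0$. For every sufficiently large integer $n$ there are $\kappa\in(0,\kappa_1)$ and $T>0$, with $|kT-(n+\frac12)\pi|\le\kappa^{1/4}$ and $e^{-\kappa T}=O(\kappa)$, and such a wave with
\[
u=\big[p_0(x-T)+p_0(x+T)\big]\vp_2(s)+O(\kappa^3).
\]
\end{itemize}
\end{Theorem}

\begin{Corollary}\label{cor}
Subcritical solitary waves exist in stratified fluids. In particular, two homogeneous layers under a free surface carry true internal solitary waves for every density ratio and all depth ratios except possibly one. Every exponentially stratified fluid under a lid carries true mode-2 solitary waves.
\end{Corollary}

\subsection{Strategy of the proof}
We follow the scheme by which Costin, Huang and Tanveer \cite{CHT}, building on \cite{CHS}, proved the Dubrovin conjecture. One writes down a quasi-solution $U$, for which $\cN(U)$ is small, and includes in it exponentially small terms where a power expansion is not enough. One replaces the linearization at $U$ by a nearby operator with an explicit Green's function. A contraction in a weighted norm then bounds the distance from $U$ to an actual solution.

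Our first quasi-solution is a single KdV hump. It can be corrected to solve \eqref{eq:main} up to a compactly supported force with a real amplitude $a(\kappa)$. This amplitude measures the tail that the hump would shed. It is expected to be exponentially small, with a Stokes constant as prefactor, but we only prove that it is continuous and $O(\kappa^4)$. If $a(\kappa)=0$, the hump is a solitary wave.

If $a(\kappa)\neq0$, we form a second quasi-solution from two humps at $x=\pm T$ and a short wave of size $a$ trapped between them. Its error is controlled \emph{relative to $a$}, however small $a$ may be. Two scalar equations remain, which to leading order are
\begin{equation}\label{eq:lead}
\cos kT=0,\qquad 4\kappa^3e^{-\kappa T}=J|a(\kappa)|.
\end{equation}
The first says that the two tails cancel outside $[-T,T]$. The second says that the flow force of the trapped wave balances that of the overlapping humps. We solve the exact equations by a topological argument, for which continuity and the upper bound on $a$ suffice.

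\begin{Note}
(i) Bound states of radiating pulses were found by formal asymptotics for model equations by Calvo and Akylas \cite{CA}. Mielke, Holmes and O'Reilly \cite{MHO} obtained multi-loop orbits homoclinic to a saddle-center in $\RR^4$, assuming that a one-loop orbit exists. Baldom\'a, Guardia and Pelinovsky \cite{BGP} obtained a sequence of one-loop orbits for a particular fourth-order equation by determining the exponentially small splitting. We need neither a given orbit nor the size of the splitting. Removing a resonance by one extra scalar unknown is in the spirit of Beale \cite{Beale}, and eliminating a multiplier by a conservation law is a familiar step in gluing constructions.

(ii) We do not decide between (a) and (b) for a given $\rho$; the formal results of \cite{AG} suggest that (b) is the typical case. We make no claim near $c_j$ for $j\ge3$, or when \eqref{eq:nondeg} fails.
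\end{Note}

\section{The equation for $c$ near $c_2$}

Throughout, $\kappa$ is sufficiently small. Constants, including those implied by $O$ and $\asymp$, are independent of $\kappa$, $T$ and $x$.

\begin{Lemma}\label{modes}
For $\lambda$ near $\lambda_2$ the eigenvalues $\omega_1<\omega_2<\cdots$ of $B$ are simple. At $\lambda=\lambda_2$ we have $\omega_1<0=\omega_2$ and $d\omega_2/d\lambda<0$. The eigenfunctions $\vp_1,\vp_2$ depend continuously on $\lambda$ in $W^{1,\infty}(0,1)$. The form $B$ is uniformly coercive on
\[
V^\perp=\{\chi\in V:\langle\chi,\vp_1\rangle=\langle\chi,\vp_2\rangle=0\}.
\]
\end{Lemma}
\begin{proof}
Since $\sup\chi^2\le2\|\chi\|_{L^2}\|\chi'\|_{L^2}$, we have $B(\chi,\chi)\ge C^{-1}\|\chi\|_V^2-C\langle\chi,\chi\rangle$. Hence the spectrum is discrete. An eigenfunction with eigenvalue $\omega$ solves
\[
\vp'=\sigma/\rho+\lambda\vp,\qquad \sigma'=-\rho(\lambda\vp'+\omega\vp),\qquad\vp(0)=0,
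\]
which is a linear system with bounded coefficients. Thus the eigenvalues are simple, and therefore analytic in $\lambda$, and the eigenfunctions are continuous in $W^{1,\infty}$. By min--max, the number of negative eigenvalues is the number of $\lambda_j<\lambda$. So $\omega_1<0=\omega_2<\omega_3$ at $\lambda_2$, and there $d\omega_2/d\lambda=-\int\vp_2^2\,dm=-\lambda_2^{-1}\int\rho(\vp_2')^2<0$. Coercivity follows from $\omega_3>0$ and the first inequality.
\end{proof}

We identify $\vp_j$ with the functional $\langle\vp_j,\cdot\rangle$ on $V$. For a vector field $G=(G_1,G_2)$ put
\[
\cD G(\chi)=\partial_x\int_0^1\rho G_1\chi\,ds-\int_0^1\rho G_2\chi'\,ds,\qquad \cL u(\chi)=-\partial_x^2\langle u,\chi\rangle+B(u,\chi).
\]
Then
\begin{equation}\label{eq:split}
\cN(u)=\cL u-\cD Q(\nabla u),\qquad Q(\xi)=\nabla f(\xi)-\xi=-\big(\xi_1\xi_2,\ \tfrac12\xi_1^2+\tfrac32\xi_2^2\big)+O(|\xi|^3),
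\end{equation}
and $Q$ is analytic near $0$. For functions $q,p$ of $x$ alone,
\[
\cL(q\vp_1)=(-q''-k^2q)\vp_1,\qquad \cL(p\vp_2)=(-p''+\kappa^2p)\vp_2 .
\]

Since $\rho$ may jump, we use norms that require smoothness only in $x$. Let $I_x=(x-1,x+1)$ and, in the sense of Bochner spaces,
\[
|v|_x=\|v\|_{H^2(I_x;L^2(0,1))}+\|v\|_{H^1(I_x;L^\infty(0,1))}.
\]
This norm controls $v$ in $L^\infty_xL^\infty_s$ and $v_x$ in $L^\infty_xL^2_s\cap L^2_xL^\infty_s$. By Leibniz's rule, $|v\tilde v|_x\le C|v|_x|\tilde v|_x$. Thus $Q$ acts on small fields through its power series, and Taylor's estimates hold in $|\cdot|_x$. Also
\begin{equation}\label{eq:DG}
\|\cD G(\vp_j)\|_{H^1(I_x)}\le C|G|_x,\qquad j=1,2.
\end{equation}

The \emph{flow force} of $u$ is
\begin{equation}\label{eq:S}
S(x)=\int_0^1\rho\,\big(u_xf_1-f(\nabla u)\big)\,ds+\frac\lambda2\int u^2\,dm .
\end{equation}
If $\sup_x|\nabla u|_x$ is small, then $u\in C^1(\RR;V)$ and $f_1\in C^1(\RR;L^2)$. Differentiating gives
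\begin{equation}\label{eq:Sprime}
S'(x)=-\cN(u)(\chi)\big|_{\chi=u_x(x,\cdot)} .
\end{equation}

\section{Analysis of the error of a quasi-solution}

Fix $K\ge1$; the constants in this section may depend on $K$. We treat two cases together:
\begin{equation}\label{eq:cases}
\begin{aligned}
&\text{one hump:} &&T=0, &&P(x)=p_0(x);\\
&\text{two humps:} &&e^{-\kappa T}\le K\kappa, &&P(x)=p_0(x-T)+p_0(x+T).
\end{aligned}
\end{equation}
Put
\[
w(x)=e^{-\kappa\max(|x|-T,\,0)},\qquad b(x)=e^{-\kappa\,||x|-T|},\qquad W(x)=3Jp_0(|x|-T).
\]
Then $b\le w$ and $|P|_x\le C\kappa^2b(x)$. For $x\ge0$,
\begin{equation}\label{eq:weights}
\int_x^\infty bw\le 2\kappa^{-1}w(x),\qquad\int_x^\infty w^2\le(T+\kappa^{-1})\,w(x).
\end{equation}

\begin{Definition}
Let $\|v\|_j=\sup_x w(x)^{-j}|v|_x$ for $j=1,2$. For $E$ even in $x$ with values in $V$, set
\begin{equation}\label{eq:norm}
e=\langle E,\vp_2\rangle,\qquad E^\flat=\nabla E-(0,e\vp_2'),\qquad \|E\|=\|e\|_1+\kappa^{-1/2}\|E^\flat\|_1 .
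\end{equation}
Let $X$ be the Banach space of such $E$ with $\|E\|<\infty$.

A \emph{source} is an expression $F=\cD G+\alpha_1(x)\vp_1+\alpha_2(x)\vp_2$, with $G_1$ odd and $G_2,\alpha_1,\alpha_2$ even in $x$. Writing $F_j=F(\vp_j)$, we measure it by
\[
[F]=\kappa^{-2}\|F_2\|_\circ+\kappa^{-1/2}\big(\|G\|_2+\|F_1\|_\circ+\|F_1\|_*\big),
\]
where
\[
\|\alpha\|_\circ=\sup_xw(x)^{-2}\|\alpha\|_{H^1(I_x)},\qquad \|\alpha\|_*=\sup_{x\ge0}w(x)^{-1}\int_x^\infty|\alpha| .
\]
\end{Definition}

The components of $E^\flat$ are $E_x$ and $\partial_s(E-e\vp_2)$. Therefore
\begin{equation}\label{eq:comp}
\|\nabla E\|_1\le C\|E\|,\qquad |e'(x)|+\|(E-e\vp_2)(x,\cdot)\|_V\le C\kappa^{1/2}w(x)\|E\| .
\end{equation}

We shall solve the equation up to multiples of two functions $\zeta_T$ and $\psi_T$. Fix a smooth even $\theta\ge0$, $\theta\not\equiv0$, supported in $[-1,1]$. Let $\zeta_T$ be the multiple of $\theta(|x|-T)\cos kx$ for which
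\begin{equation}\label{eq:zeta}
\int_0^\infty\zeta_T(x)\cos kx\,dx=1.
\end{equation}
It is bounded with its derivatives, uniformly in $T$.

The operator $L=\partial_t^2-4+12\sech^2t$ annihilates
\[
y_1=\sech^2t\tanh t,\qquad y_2=\tfrac{15}{8}(1-t\tanh t)\sech^2t-\tfrac58-\tfrac14\cosh^2t,
\]
and $y_1'y_2-y_1y_2'=1$. Fix a smooth $\Theta$ equal to $0$ for $t\le-1$ and to $1$ for $t\ge1$. Then $\Psi=L(\Theta y_2)$ is supported in $[-1,1]$, and Green's formula gives
\begin{equation}\label{eq:Psi}
\int_\RR\Psi y_1\,dt=-1 .
\end{equation}
Put $\psi_T(x)=\Psi(\kappa(|x|-T)/2)$ for two humps, and $\psi_0=0$.

\begin{Theorem}\label{Thm2}
Assume \eqref{eq:cases}. Let $U$ be even, with values in $V$, and suppose that
\begin{equation}\label{eq:H}
|\nabla U-(0,P\vp_2')|_x\le K\kappa^3b(x),\qquad \cN(U)=-F-\mu_0\zeta_T\vp_1,
\end{equation}
where $\mu_0\in\RR$, $[F]\le\ve\le K\kappa^3$ and $\ve T\le K\kappa^2$. If $\kappa$ is small, there are $E\in X$ and $\mu,\nu\in\RR$ such that
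\begin{gather}
\cN(U+E)=-(\mu_0+\mu)\zeta_T\vp_1-\nu\psi_T\vp_2,\label{eq:corr}\\
\|E\|\le C\ve,\qquad|\mu|\le\|F_1\|_*+C\kappa\ve .\label{eq:corrb}
\end{gather}
If $U$ and $F$ depend continuously on $(\kappa,T)$, so do $E$ and $\mu$.
\end{Theorem}

Continuity in the parameters is always meant locally in $x$: in each norm $|\cdot|_x$ for gradients and for $G$, and in each $H^1(I_x)$ for the $\alpha_j$.

Theorem \ref{Thm2} rests on two lemmas, proved in \S\ref{secG} and \S\ref{secM}. The first inverts an operator close to the linearization at $U$, in which the modes are decoupled. The second estimates the remaining terms.

\begin{Lemma}\label{lemG}
There is a linear map sending each source with $[F]<\infty$ to $E=\cG F\in X$ and $\mu,\nu\in\RR$ such that
\[
\cL E-We\vp_2=F-\mu\zeta_T\vp_1-\nu\psi_T\vp_2,\qquad\|E\|\le C_0[F],\qquad|\mu|\le\|F_1\|_* .
\]
If $F$ is continuous in $(\kappa,T)$ and $[F]$ is bounded, then $E$ and $\mu$ are continuous.
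\end{Lemma}

\begin{Lemma}\label{lemM}
Let $U$ satisfy the bound in \eqref{eq:H}, and put
\[
\cM(E)=\cD\big(Q(\nabla U+\nabla E)-Q(\nabla U)\big)-We\vp_2 .
\]
If $\|E\|,\|\tilde E\|\le r\le\kappa^2$, then
\begin{align}
[\cM(E)-\cM(\tilde E)]&\le C\big(\kappa^{1/2}+r\kappa^{-2}+r\kappa^{-1/2}T\big)\|E-\tilde E\|,\label{eq:M1}\\
\|\cM(E)(\vp_1)\|_*&\le C(\kappa+rT)\|E\|.\label{eq:M2}
\end{align}
\end{Lemma}

\noindent{\bf Proof of Theorem \ref{Thm2}.}
Consider the map $E\mapsto\cG(F+\cM(E))$ on the ball of radius $r=2C_0\ve$ in $X$. It sends $0$ to a point of norm at most $r/2$. By \eqref{eq:M1} and the assumptions on $\ve$, its Lipschitz constant is $O(\kappa^{1/2})$. So it is a contraction of the ball.

At the fixed point the terms $We\vp_2$ cancel, and \eqref{eq:split} gives \eqref{eq:corr}. The bound on $\mu$ follows from Lemma \ref{lemG} and \eqref{eq:M2}. The iterates starting from $0$ are continuous in $(\kappa,T)$ by Lemma \ref{lemG}, and they converge uniformly in the parameters. Hence $E$ is continuous, and then so is $\mu$. \qed

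\subsection{The Green's function and proof of Lemma \ref{lemG}}\label{secG}
Write $E=q\vp_1+e\vp_2+h$ with $h(x,\cdot)\in V^\perp$. We must solve
\begin{gather}
-q''-k^2q=F_1-\mu\zeta_T,\label{eq:q}\\
-e''+(\kappa^2-W)e=F_2-\nu\psi_T,\label{eq:e}\\
\cL h=\cD G\quad\text{on }V^\perp.\label{eq:h}
\end{gather}

\subsubsection{Bounds on $q$}
Take
\begin{equation}\label{eq:qsol}
\mu=\int_0^\infty F_1(t)\cos kt\,dt,\qquad q(x)=\frac1k\int_x^\infty\sin k(x-t)\,\big(F_1-\mu\zeta_T\big)(t)\,dt .
\end{equation}
Then \eqref{eq:q} holds and $|\mu|\le\|F_1\|_*$. By \eqref{eq:zeta}, $q'(0)=0$, so $q$ is even. Since $\zeta_T$ vanishes for $x>T+1$, we have $|q|+|q'|\le Cw\|F_1\|_*$. The equation then gives
\begin{equation}\label{eq:qb}
\|q\|_{H^3(I_x)}\le Cw(x)\big(\|F_1\|_*+\|F_1\|_\circ\big).
\end{equation}

\subsubsection{Bounds on $e$}
For $x\ge0$ use the variable $t=\kappa(x-T)/2\ge-\tau$, where $\tau=\kappa T/2$. Put $\gamma=4\kappa^{-2}F_2$ and $A=\kappa^{-2}\|F_2\|_\circ$. Then $|\gamma|\le CA\min(1,e^{-4t})$, and \eqref{eq:e} with $\nu=0$ reads $Le=-\gamma$. We have
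\[
|y_1|+|y_1'|\le Ce^{-2|t|},\qquad |y_2|+|y_2'|\le Ce^{2|t|}.
\]
Hence the solution
\[
e_+(t)=-y_1(t)\int_0^ty_2\gamma-y_2(t)\int_t^\infty y_1\gamma
\]
satisfies $|e_+|+|\partial_te_+|\le CAe^{-2t}$ for $t\ge0$, and $\partial_te_+(0)=0$. For one hump we take $e=e_+$ and $\nu=0$.

For two humps $\tau$ is large, so $|y_2'(-\tau)|\ge C^{-1}e^{2\tau}$. We also use the solution
\[
e_-(t)=-y_1(t)\int_0^ty_2\gamma+y_2(t)\Big(d+\int_{-\tau}^ty_1\gamma\Big),\qquad d=\frac{y_1'(-\tau)}{y_2'(-\tau)}\int_0^{-\tau}y_2\gamma .
\]
Here $|d|\le CAe^{-2\tau}$ and $\partial_te_-(-\tau)=0$. Also $|e_-|+|\partial_te_-|\le CA$ on $[-\tau,1]$. The two formulas show that $e_+-e_-=\tilde\nu y_2$ for a constant $\tilde\nu$, and evaluation at $t=0$ gives $|\tilde\nu|\le CA$. The function $e=e_-+\tilde\nu\Theta y_2$ equals $e_+$ for $t\ge1$ and solves \eqref{eq:e} with $\nu=\kappa^2\tilde\nu/4$.

In both cases $de/dx=0$ at $x=0$, so the even extension solves \eqref{eq:e} on $\RR$. We return to the variable $x$ and use the equation to bound $e''$ and $e'''$, noting that $W$ is Lipschitz. This gives
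\begin{equation}\label{eq:eb}
\|e\|_1+\kappa^{-1}\|e'\|_1\le C\kappa^{-2}\|F_2\|_\circ .
\end{equation}

\subsubsection{Bounds on $h$}
By Lemma \ref{modes} and the Lax--Milgram theorem, \eqref{eq:h} has a unique solution with $\nabla h\in L^2(\RR\times(0,1))$. By uniqueness it is even.

Let $\eta(x)=e^{-\delta|x-x_0|}$, with $\delta>0$ small and fixed, and test the equation with $\eta^2h$. Since $|\eta'|\le\delta\eta$, coercivity and Poincar\'e's inequality in $s$ give $\|\eta\nabla h\|_{L^2}\le C\|\eta G\|_{L^2}$. The equation commutes with $\partial_x$, so the same holds for two $x$-derivatives. As $w(x)\le e^{\kappa|x-x_0|}w(x_0)$, for $4\kappa\le\delta$ we obtain
\begin{equation}\label{eq:hL2}
\|\nabla h\|_{H^2(I_x;L^2)}\le Cw(x)^2\|G\|_2 .
\end{equation}

It remains to bound $\nabla h$ in $H^1(I_x;L^\infty)$. On all of $V$ we have $\cL h=\cD G-\sum_j\cD G(\vp_j)\vp_j$. Consequently $\sigma=\rho(h_s-\lambda h+G_2)$ satisfies
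\[
\sigma_s=-\rho\Big(h_{xx}+\lambda h_s+\partial_xG_1-\sum_{j=1}^2\cD G(\vp_j)\vp_j\Big).
\]
By \eqref{eq:hL2} and \eqref{eq:DG}, the functions $\sigma$, $h$ and $h_x$ are bounded in $H^1(I_x;H^1(0,1))$ by $Cw^2\|G\|_2$. Since $H^1(0,1)\subset L^\infty$ and $h_s=\sigma/\rho+\lambda h-G_2$, it follows that
\begin{equation}\label{eq:hb}
\|\nabla h\|_2\le C\|G\|_2 .
\end{equation}

Together, \eqref{eq:qb}, \eqref{eq:eb} and \eqref{eq:hb} give $\|E\|\le C_0[F]$.

The continuity of $\mu$, $q$ and $e$ follows from their formulas by dominated convergence. For $h$, add $(k^2+1)\sum_j\langle\cdot,\vp_j\rangle\langle\cdot,\vp_j\rangle$ to $B$. This gives a coercive problem on the fixed space $V$ which depends continuously on $\kappa$, and $h$ is the projection of its solution on $V^\perp$. The estimates above, applied to differences, then show that $h$ is continuous. \qed

\subsection{The remaining terms and proof of Lemma \ref{lemM}}\label{secM}
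Write
\[
Q(\nabla U+\nabla E)-Q(\nabla U)=G^{\rm lin}+G^{\rm nl}(E),\qquad G^{\rm lin}=Q'(\nabla U)\nabla E .
\]
Since $|\nabla U|_x\le C\kappa^2b$, we have $|G^{\rm lin}|_x\le C\kappa^2bw\|E\|$. By \eqref{eq:DG} and \eqref{eq:weights},
\begin{equation}\label{eq:lin1}
\|G^{\rm lin}\|_2+\|\cD G^{\rm lin}(\vp_1)\|_\circ+\|\cD G^{\rm lin}(\vp_1)\|_*\le C\kappa\|E\| .
\end{equation}
The $\vp_2$ component needs more precision. By \eqref{eq:split}, \eqref{eq:H} and the bound $\|E^\flat\|_1\le\kappa^{1/2}\|E\|$,
\[
\big|G^{\rm lin}+(0,3Pe(\vp_2')^2)\big|_x\le C\kappa^{5/2}w^2\|E\| .
\]
Thus $\cD G^{\rm lin}(\vp_2)=3JPe$ up to an error of this size in $H^1(I_x)$. For one hump, $3JP=W$. For two humps, $3JP-W=3Jp_0(|x|+T)$, which is $O(\kappa^3w)$ in $H^1(I_x)$ by \eqref{eq:cases}. In both cases
\begin{equation}\label{eq:lin2}
\|\cD G^{\rm lin}(\vp_2)-We\|_\circ\le C\kappa^{5/2}\|E\| .
\end{equation}
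By \eqref{eq:lin1} and \eqref{eq:lin2}, the linear part of $\cM$ contributes $C\kappa^{1/2}$ to \eqref{eq:M1} and $C\kappa$ to \eqref{eq:M2}.

For the nonlinear part, $G^{\rm nl}(0)=0$ and
\[
|G^{\rm nl}(E)-G^{\rm nl}(\tilde E)|_x\le Crw^2\|E-\tilde E\| .
\]
By \eqref{eq:DG} and \eqref{eq:weights}, it contributes $Cr\big(\kappa^{-2}+\kappa^{-1/2}(T+\kappa^{-1})\big)$ to \eqref{eq:M1} and $Cr(T+\kappa^{-1})$ to \eqref{eq:M2}. Since $r\le\kappa^2$, the lemma follows. \qed

\section{The quasi-solution with one hump}

Let $T=0$, so that $w=b=e^{-\kappa|x|}$. We take
\begin{equation}\label{eq:U1}
U_*=p_0\vp_2+q_0\vp_1,\qquad q_0=-\frac{3p_0^2}{2k^2}\int_0^1\rho(\vp_2')^2\vp_1'\,ds .
\end{equation}

\begin{Proposition}\label{one}
For every small $\kappa>0$ there are an even function $u_*=U_*+E_*$ and a real number $a=a(\kappa)$, both continuous in $\kappa$, such that
\begin{equation}\label{eq:one}
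\cN(u_*)=-a\zeta_0\vp_1,\qquad\|E_*\|\le C\kappa^3,\qquad|a|\le C\kappa^4 .
\end{equation}
In particular,
\begin{equation}\label{eq:oneb}
|\nabla u_*-(0,p_0\vp_2')|_x\le C\kappa^3e^{-\kappa|x|}.
\end{equation}
\end{Proposition}
\begin{proof}
Each derivative of $p_0$ gains a factor $\kappa$, so $U_*$ satisfies the bound in \eqref{eq:H}. By \eqref{eq:split},
\[
\big|Q(\nabla U_*)+(0,\tfrac32p_0^2(\vp_2')^2)\big|_x\le C\kappa^5w^2 .
\]
By \eqref{eq:p0}, the residual is
\[
F=-\cN(U_*)=\cD Q(\nabla U_*)+(q_0''+k^2q_0)\vp_1-\tfrac32Jp_0^2\vp_2 .
\]
The terms of order $\kappa^4$ cancel in $F_1$ by \eqref{eq:U1}, and in $F_2$ by the definition of $J$. Therefore
\[
\|F_1\|_\circ+\|F_2\|_\circ\le C\kappa^5,\qquad \|F_1\|_*+\|Q(\nabla U_*)\|_2\le C\kappa^4,
\]
and $[F]\le C\kappa^3$. We apply Theorem \ref{Thm2} with $\mu_0=0$ and $\ve=C\kappa^3$, and set $a=\mu$.
\end{proof}

\section{The quasi-solution with two humps}

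When $a(\kappa)\ne0$, define
\[
\Lambda(\kappa,T)=\frac{4\kappa^3e^{-\kappa T}}{J|a(\kappa)|}.
\]
We call $(\kappa,T)$ \emph{balanced} if $\frac12\le\Lambda\le2$; compare \eqref{eq:lead}. For balanced parameters, \eqref{eq:one} gives
\begin{equation}\label{eq:bal}
|a|\asymp\kappa^3e^{-\kappa T},\qquad e^{-\kappa T}\le C\kappa,\qquad |a|T\le C\kappa^2 .
\end{equation}

Let $z$ be the function $q$ given by \eqref{eq:qsol} for $F_1=a\zeta_0(x-T)+a\zeta_0(x+T)$, and let $\mu_0$ be the corresponding multiplier. Thus
\begin{equation}\label{eq:z}
-z''-k^2z=a\zeta_0(x-T)+a\zeta_0(x+T)-\mu_0\zeta_T .
\end{equation}
This is the trapped wave. It is even, it vanishes for $|x|\ge T+1$, and $\|z\|_{H^3(I_x)}\le C|a|$. Since $\zeta_0$ is even and $\int_\RR\zeta_0\cos kx\,dx=2$,
\begin{equation}\label{eq:z0}
\mu_0=2a\cos kT,\qquad kz(0)=-2a\sin kT+O(|a\cos kT|).
\end{equation}
The second quasi-solution is
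\begin{equation}\label{eq:U2}
U=u_++u_-+z\vp_1,\qquad u_\pm(x,s)=u_*(x\mp T,s).
\end{equation}

\begin{Proposition}\label{two}
For balanced $(\kappa,T)$ there are $E\in X$ and $M,\nu\in\RR$ such that $u=U+E$ satisfies
\begin{equation}\label{eq:two}
\cN(u)=-M\zeta_T\vp_1-\nu\psi_T\vp_2,\qquad \|E\|\le C|a|,\qquad \frac{M}{2a}=\cos kT+O(\kappa^{1/2}).
\end{equation}
Both $u$ and $M$ are continuous in $(\kappa,T)$.
\end{Proposition}
\begin{proof}
For $|x|\le T+2$ we have $b(x)\ge e^{-\kappa T}$. Hence $|\nabla(z\vp_1)|_x\le C\kappa^3b(x)$ by \eqref{eq:bal}. Together with \eqref{eq:oneb}, this gives the bound in \eqref{eq:H}.

By \eqref{eq:one} and \eqref{eq:z},
\[
\cN(U)=-\cD R-\mu_0\zeta_T\vp_1,\qquad R=Q(\nabla U)-Q(\nabla u_+)-Q(\nabla u_-).
\]
Every term in the power series for $R$ is at least quadratic, and it contains either $z$ or both humps. Also $e^{-\kappa|x-T|-\kappa|x+T|}=e^{-2\kappa T}w^2$. Therefore
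\[
|R|_x\le C\kappa^4e^{-2\kappa T}w^2+C\kappa^2|a|\,bw\le C|a|\big(\kappa e^{-\kappa T}w^2+\kappa^2bw\big).
\]
By \eqref{eq:bal}, $\|R\|_2\le C\kappa^2|a|$. By \eqref{eq:weights} and the inequality $(1+t)e^{-t}\le2e^{-t/2}$,
\[
\|\cD R(\vp_1)\|_*\le C|a|\big((1+\kappa T)e^{-\kappa T}+\kappa\big)\le C\kappa^{1/2}|a| .
\]
Thus $[\cD R]\le C|a|$. In view of \eqref{eq:bal}, Theorem \ref{Thm2} applies with $F=\cD R$ and $\ve=C|a|$. It gives $|\mu|\le C\kappa^{1/2}|a|$, and we set $M=\mu_0+\mu$.
\end{proof}

These estimates are too coarse to give the sign of $\nu$ directly. We use instead the flow force \eqref{eq:S} at the midpoint, where $u$ is so small that its leading terms suffice.

\begin{Proposition}\label{flux}
Let $u$ be as in Proposition \ref{two}.

{\rm (i)} $S(0)=2a^2\big(1-\Lambda^2+O(|\cos kT|+\kappa^{1/2})\big)$.

{\rm (ii)} If $M=0$ and $S(0)=0$, then $\nu=0$.
\end{Proposition}
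\begin{proof}
Let $p=\langle u,\vp_2\rangle$.

(i) We apply \eqref{eq:norm} and \eqref{eq:comp} to $E_*$ at $x=T$ and to $E$ at $x=0$. This gives
\[
u(0,\cdot)=p(0)\vp_2+z(0)\vp_1+v,\qquad\langle v,\vp_2\rangle=0,
\]
where, by \eqref{eq:bal},
\begin{gather*}
\|v\|_V\le C\kappa^{7/2}e^{-\kappa T}+C\kappa^{1/2}|a|\le C\kappa^{1/2}|a|,\\
p(0)=2p_0(T)+O(|a|)=\frac{8\kappa^2}{J}e^{-\kappa T}+O(|a|).
\end{gather*}
In particular, $\kappa p(0)=2|a|\Lambda+O(\kappa|a|)$.

Moreover $\sup_s|u_s(0,s)|\le C|a|/\kappa$. The cube of this bound is $O(\kappa a^2)$, because $|a|\le C\kappa^4$. Since $u$ is even, $u_x(0,\cdot)=0$, and so
\[
2S(0)=-B\big(u(0,\cdot),u(0,\cdot)\big)+O(\kappa a^2)=k^2z(0)^2-\kappa^2p(0)^2+O(\kappa^{1/2}a^2).
\]
Now (i) follows from \eqref{eq:z0}.

(ii) If $M=0$, then \eqref{eq:Sprime} and \eqref{eq:two} give $S'=\nu\psi_Tp'$. Since $S(0)=S(+\infty)=0$, we get $\nu\int_0^\infty\psi_Tp'\,dx=0$.

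Let $t=\kappa(x-T)/2\in[-1,1]$. By \eqref{eq:comp} and \eqref{eq:bal},
\[
p'(x)=p_0'(x-T)+O(\kappa^{7/2})=-\frac{\kappa^3}{J}y_1(t)+O(\kappa^{7/2}).
\]
By \eqref{eq:Psi}, the integral equals $2\kappa^2/J+O(\kappa^{5/2})$, which is not zero.
\end{proof}

\section{End of proof of Theorem \ref{Thm1}}

If $a(\kappa)=0$ for all small $\kappa$, then Proposition \ref{one} gives (a).

Otherwise, given $\kappa_1>0$, choose a small $\kappa_+<\kappa_1$ with $a(\kappa_+)\ne0$. Let $(\kappa_-,\kappa_+]$, with $\kappa_-\ge0$, be the largest interval of this form on which $a$ does not vanish. On this interval the functions
\[
\Lambda_n(\kappa)=\Lambda\Big(\kappa,\frac{(n+\frac12)\pi}{k(\kappa)}\Big)
\]
are continuous. For all large $n$ we have $\Lambda_n(\kappa_+)<\frac23$. Fix such an $n$.

We claim that $\Lambda_n(\kappa)\to\infty$ as $\kappa\downarrow\kappa_-$. If $\kappa_->0$, this holds because $a(\kappa_-)=0$. If $\kappa_-=0$, it holds because $|a|\le C\kappa^4$, while the exponential factor in $\Lambda_n$ tends to $1$. Hence there is an interval $[\kappa',\kappa'']\subset(\kappa_-,\kappa_+)$ with
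\[
\Lambda_n(\kappa')=\tfrac32,\qquad\Lambda_n(\kappa'')=\tfrac23,\qquad\tfrac23\le\Lambda_n\le\tfrac32\ \text{ on }[\kappa',\kappa''].
\]

On the rectangle $(\kappa,\vartheta)\in[\kappa',\kappa'']\times[-1,1]$ put
\[
T=\frac{(n+\frac12)\pi+\vartheta\kappa^{1/4}}{k(\kappa)} .
\]
Then $\Lambda=\Lambda_n\,(1+O(\kappa^{5/4}))$, so these parameters are balanced. By Propositions \ref{two} and \ref{flux}, the two functions
\[
\frac{M}{2a}=(-1)^{n+1}\sin(\vartheta\kappa^{1/4})+O(\kappa^{1/2}),\qquad \frac{S(0)}{2a^2}=1-\Lambda_n(\kappa)^2+O(\kappa^{1/4})
\]
are continuous on the rectangle. The implied constants do not depend on $n$ or $\kappa_+$. So, if $\kappa_+$ was chosen small enough, the first function has opposite signs on the sides $\vartheta=\pm1$. The second is negative on $\kappa=\kappa'$ and positive on $\kappa=\kappa''$.

By the Poincar\'e--Miranda theorem, the two functions have a common zero. At that point $\nu=0$ by Proposition \ref{flux}(ii), and hence $\cN(u)=0$. By \eqref{eq:H} and \eqref{eq:two},
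\[
|\nabla u-(0,P\vp_2')|_x\le C\kappa^3w(x).
\]
Integrating in $s$ gives $u=P\vp_2+O(\kappa^3w)$. Thus $u$ is nonzero, $1+u_s>0$, and both $u$ and $\nabla u$ decay exponentially. This proves (b).

In either case $\kappa$ can be taken arbitrarily small, which gives a sequence of speeds decreasing to $c_2$. \qed

\section{Appendix: Condition \eqref{eq:nondeg} for two stratifications}

Since $c_2<c_1$, the waves of Theorem \ref{Thm1} are subcritical. The following computations complete the proof of Corollary \ref{cor}.

\subsection{Two layers under a free surface}
Let $\rho=1$ on $(0,d)$ and $\rho=r\in(0,1)$ on $(d,1)$. Then $m=(1-r)\delta_d+r\delta_1$. A function in the kernel of $B$ is linear in each layer. We normalize its slopes to be $1$ below and $-\beta$ above. The equations are
\[
1+r\beta=\lambda(1-r)d,\qquad-\beta=\lambda\big(d-\beta(1-d)\big).
\]
Put $D=d/(1-d)$. Eliminating $\lambda$ gives $D(1+\beta)=\beta(1+r\beta)$. This quadratic has one root of each sign, and the positive root gives the larger value $\lambda_2$.

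The integral in \eqref{eq:nondeg} equals $(1-d)(D-r\beta^3)$. It vanishes exactly when $\beta^3+\beta^2-\beta=1/r$. The left side is at most $1$ on $[0,1]$ and increases on $[1,\infty)$, so this equation has exactly one positive root $\beta_r$. Thus \eqref{eq:nondeg} fails only for the depth ratio $D=r\beta_r^3$.

\subsection{Exponential density under a lid}
Let $\rho=e^{-2\delta s}$ with $\delta>0$. Then $2\delta\lambda_j=\delta^2+j^2\pi^2$ and $\vp=e^{\delta s}\sin2\pi s$. Hence
\[
\int_0^1\rho(\vp')^3ds=\int_0^1e^{\delta s}\big(\delta\sin2\pi s+2\pi\cos2\pi s\big)^3ds=-\frac{16\pi^3\delta\,(e^\delta-1)}{\delta^2+36\pi^2}\ne0 .
\]

\end{document}
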